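\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\pa}{\partial}
\newcommand{\zbar}{{\bar z}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\kk}{{\mathfrak k}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\TT}{{\mathcal T}}
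\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ov}{\overline}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Stable harmonic planes in symmetric spaces]
{Stable harmonic planes in compact symmetric spaces, without growth conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stable harmonic maps from the plane to any symmetric space of
compact type, with no hypothesis on the growth of the energy. Each is
holomorphic into a totally geodesic Hermitian symmetric subspace, and is constant
if the second homotopy group of the target vanishes. For the latter targets we
prove an interior gradient estimate for stable harmonic discs, with one constant
serving for all compact semisimple Lie groups. We also characterize the harmonic
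maps from the plane which have finite Morse index. They all have finite uniton
number and, when the target is a Lie group, they are exactly the harmonic
$2$-spheres.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{BRS}, F.~E.\ Burstall, J.~H.\ Rawnsley and S.~M.\ Salamon classified the
stable harmonic $2$-spheres in a symmetric space $N$ of compact type, see also
\cite{BuRa}: such a map is holomorphic into a totally geodesic Hermitian
symmetric subspace, and is constant if $\pi_2(N)=0$. A harmonic map of finite
energy from the plane extends to the $2$-sphere \cite{SaUh}, so this is also a
classification of the stable harmonic maps $\R^2\to N$ \emph{of finite energy}.
The proof rests on the Birkhoff--Grothendieck theorem, and says nothing when the
energy is infinite. We solve the \emph{stable Bernstein problem} which remains:
the classification holds with no condition at infinity, see Theorem
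\ref{thm:plane}.

For minimal surfaces in $\R^3$, the stable Bernstein theorem \cite{dCPe,FiSc} is
accompanied by the curvature estimate of R.\ Schoen \cite{Sch}, and by the
theorem of D.\ Fischer-Colbrie \cite{Fis} that finite index is equivalent to
finite total curvature. We obtain counterparts of both, see Theorems
\ref{thm:disc} and \ref{thm:index}.

The earlier results known to us which need no bound on the energy come from
averaging the second variation over a finite-dimensional space of vector fields
on the target. For spheres of dimension at least three this gives an inequality
$\int\zeta^2|\dd\phi|^2\le C\int|\dd\zeta|^2$, and so a Liouville theorem, see
R.\ Schoen and K.\ Uhlenbeck \cite{ScUh}. The same method applies to the
symmetric spaces listed by R.\ Howard and S.~W.\ Wei \cite{HoWe} and by Y.\
Ohnita \cite{Ohn}, which include $\mathrm{SU}(n)$ and $\mathrm{Sp}(n)$; for
those targets it also shows that finite index implies finite energy. For
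Hermitian targets the average is zero, and this gives holomorphicity on closed
surfaces \cite{BBB}. On the remaining spaces the average has the wrong sign.
These include the groups $\mathrm{Spin}(n)$ with $n\ge 7$, the groups $F_4$,
$E_6$, $E_7$, $E_8$, and spaces with $\pi_2=\Z_2$ such as
$\mathrm{SU}(n)/\mathrm{SO}(n)$, $n\geq 3$. There are regularity theorems for
stable maps which cover such groups, see \cite{Hsu,Kra}, but they concern maps
whose energy is already under control.

Our method treats all targets at once. In Section \ref{sec:second} we express the
second variation in terms of Uhlenbeck's extended solution \cite{Uhl}, taken in
the adjoint representation, and its Grassmannian model \cite{Seg}. The pull-back
of the tangent bundle appears there as a quotient $W_1/W_0$ of two holomorphic
subbundles of a trivial bundle of Hilbert spaces. The second variation becomes
the squared norm of $\psi_{\zbar}$ modulo $W_0$, less that of $\psi_z$ modulo
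$W_1$, where $\psi$ is \emph{any} function with the required component in
$W_1\ominus W_0$, see Proposition \ref{prop:second}. We can therefore test
stability with rational functions whose residues lie in $W_0$, and no
$\ov\pa$-problem has to be solved. The integration by parts behind this goes back
to M.~J.\ Micallef \cite{Mic}, see also \cite{MiMo}. For minimal surfaces in flat
spaces, holomorphicity has recently been deduced from stability in related
situations by N.\ Sagman and T.-R.\ Thalmaier \cite{SaTh}, and by C.\ Li and Y.\
Wang \cite{LiWa}, who also work with sections singular at one point. For the
index of maps of finite uniton number on closed surfaces, see \cite{Per}.

The main theorems are stated in Section \ref{sec:results}, without loop groups.
Section \ref{sec:algebra} contains the three facts about Lie algebras that we
need. Stable maps are treated in Section \ref{sec:stable}. In Section
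\ref{sec:index} we give a criterion for finite index which is valid for every
target (Theorem \ref{thm:criterion}), and an example of an unstable map of finite
index and infinite energy.

\section{Stable maps and maps of finite index}\label{sec:results}

Throughout, $N$ is a Riemannian symmetric space of compact type, and $R^N$ is its
curvature tensor, extended by complex linearity. We write $\D$ for the open unit
disc in $\C$. The \emph{index} of a harmonic map $\phi$ from a Riemann surface to
$N$ is the supremum of the dimensions of the spaces of compactly supported
sections of $\phi^{-1}TN$ on which the second variation of the energy is negative
definite; $\phi$ is \emph{stable} if its index is zero. Both notions are
conformally invariant.

\begin{thm}\label{thm:plane}
A harmonic map $\phi:\C\to N$ is stable if and only if\/ $\phi^{-1}T^{\C}N$ has a
parallel complex subbundle $V$ such that
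\begin{equation}\label{split}
R^N(\phi_z,V)=0 \quad\text{and}\quad R^N(\phi_{\zbar},V^{\perp})=0\,.
\end{equation}
In that case, $\phi$ is the composition of a holomorphic map into a Hermitian
symmetric space $N'$ of compact type (possibly a point) and a totally geodesic
immersion $N'\to N$. Further,

{\rm (i)} if $\pi_2(N)=0$, then $\phi$ is constant;

{\rm (ii)} if $N$ is irreducible and Hermitian, then $\phi$ is holomorphic or
antiholomorphic.
\end{thm}

Part (i) has the following local form. Here, and later, $\|\cdot\|$ denotes the
operator norm.

\begin{thm}\label{thm:disc}
If $\pi_2(N)=0$, there is a constant $C$, depending only on $N$, such that every
stable harmonic map $\phi:\D\to N$ satisfies
$$
|\dd\phi|\le \frac{C}{1-|z|^2}\,.
$$
If $N$ is any compact semisimple Lie group with a bi-invariant metric, then, for
every unit vector $v\in\R^2$,
\begin{equation}\label{universal}
\bigl\|\ad(\phi^{-1}\pa_v\phi)\bigr\|\le\frac{256}{1-|z|^2}\,.
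\end{equation}
\end{thm}

Maps of finite uniton number are those built from a constant map by finitely many
of the algebraic operations of \cite{Uhl}; we recall a definition in
\S\ref{sec:second}A.

\begin{thm}\label{thm:index}
Every harmonic map $\phi:\C\to N$ of finite index has finite uniton number.
Further,

{\rm (i)} if $\pi_2(N)=0$, a harmonic map $\C\to N$ has finite index if and only
if it has finite energy;

{\rm (ii)} if $N$ is irreducible and Hermitian, a harmonic map $\C\to N$ has
finite index if and only if it has finite energy, or is holomorphic or
antiholomorphic.
\end{thm}

\begin{cor}
{\rm (i)} If a harmonic map from a $2$-torus to $N$ is stable on every finite
covering torus, then its lift to $\C$ is as in Theorem \ref{thm:plane}.

{\rm (ii)} If $\pi_2(N)=0$, every stable harmonic map $\phi$ from a simply
connected Riemann surface to $N$ satisfies
$\int\zeta^2|\dd\phi|^2\le C^2\int|\dd\zeta|^2$ for all smooth real functions
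$\zeta$ of compact support.
\end{cor}

\begin{proof}
(i) A compact subset of $\C$ embeds in some finite covering torus, so the lift is
stable.

(ii) On the plane or the sphere, $\phi$ is constant. On the disc, combine Theorem
\ref{thm:disc} with Hardy's inequality
$\int\zeta^2(1-|z|^2)^{-2}\le\int|\dd\zeta|^2$.
\end{proof}

\begin{rem}
(i) Condition \eqref{split} is preserved by composition with any entire function.
So, when non-constant stable maps exist, their energy can grow arbitrarily fast.

(ii) If $\pi_2(N)\ne0$, there is a non-constant stable harmonic $2$-sphere in $N$
\cite{SaUh}. Its dilations show that the hypothesis of Theorem \ref{thm:disc} is
necessary.

(iii) For $\mathrm{SU}(n)$, \eqref{universal} bounds the operator norm of the
matrix $\pa_v\phi$ independently of $n$. It is a two-dimensional version of the
fact that a stable geodesic $t\mapsto\exp(tx)$, $0\le t\le1$, has
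$\|\ad x\|\le2\pi$. We have not tried to find the best constant.

(iv) The plane cannot be replaced by the cylinder. Indeed, the projection
$\R\times S^1\to S^1$, followed by a shortest non-contractible geodesic of
$\mathrm{SO}(3)$, is stable and has infinite energy.

(v) In both cases of Theorem \ref{thm:index}, a map of finite index is stable or
has finite energy. This fails for $\mathrm{SU}(3)/\mathrm{SO}(3)$, see Example
\ref{exm:wu}.
\end{rem}

\section{The second variation in the Grassmannian model}\label{sec:second}

A. \emph{Extended frames}

\medskip

Let $M$ be $\C$ or $\D$. As $M$ is simply connected, we may replace $N$ by its
universal cover. Thus $N=G/K$, where $G$ is compact, semisimple and simply
connected, and acts almost effectively, and $K$ is the connected group of fixed
points of an involution $\si$. We write $\g=\kk\oplus\pp$ for the
\emph{complexified} Lie algebra of $G$ and its decomposition into the
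$(\pm1)$-eigenspaces of $\si$, and a bar for conjugation with respect to the
compact form. The algebra $\kk$ acts faithfully on $\pp$. The metric of $N$ comes
from an inner product invariant under $G$ and $\si$. Let $B$ be its complex
bilinear extension to $\g$, and set $\langle x,y\rangle=B(x,\bar y)$; then
$(\ad x)^*=-\ad\bar x$.

Let $\phi:M\to N$ be harmonic. After applying an isometry, we may choose a lift
$F:M\to G$ with $F(0)$ the identity. Write $F^{-1}F_z=a+A$, with $a\in\kk$ and
$A\in\pp$. The lift identifies $\phi^{-1}T^{\C}N$ with $M\times\pp$, and $\phi_z$
with $A$. The connection becomes $\nabla_z=\pa_z+\ad a$,
$\nabla_{\zbar}=\pa_{\zbar}+\ad\bar a$, the curvature is $R^N(x,y)=-\ad[x,y]$,
and the harmonic map equation is $\nabla_{\zbar}A=0$. The second variation of the
energy, extended to a Hermitian form on compactly supported maps $Y:M\to\pp$, is
$4I$ where
\begin{equation}\label{I}
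I(Y)=\frac12\int_M |\nabla_zY|^2+|\nabla_{\zbar}Y|^2
      -\bigl|[A,Y]\bigr|^2-\bigl|[\bar A,Y]\bigr|^2 .
\end{equation}
A real quadratic form and its Hermitian extension have the same index. By
approximation in $H^1$, we may allow $Y$ to be Lipschitz.

As is well known, see \cite{Uhl,DPW}, the $1$-form
$$
\alpha_{\la}=(a+\la^{-1}A)\,\dd z+(\bar a+\la\bar A)\,\dd\zbar
$$
is flat for every $\la\in\C\setminus\{0\}$. The \emph{extended frame} is the
solution $\Phi=\Phi_{\la}:M\to\Aut(\g)$ of
\begin{equation}\label{frame}
\Phi_{\la}^{-1}\dd\Phi_{\la}=\ad\alpha_{\la}\,,\qquad \Phi_{\la}(0)=\mathrm{Id}\,.
\end{equation}
It is holomorphic in $\la\in\C\setminus\{0\}$, preserves $B$, and satisfies
\begin{equation}\label{symm}
\Phi_{-\la}=\si\Phi_{\la}\si\,,\qquad
\ov{\Phi_{\la}x}=\Phi_{1/\bar\la}\,\bar x\,;
\end{equation}
in particular, it is unitary when $|\la|=1$. We say that $\phi$ has \emph{finite
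uniton number} if $\Phi$ is a Laurent polynomial in $\la$. The product
$\Phi_{\la}\Phi_1^{-1}$ is an extended solution, in the sense of \cite{Uhl}, for
the Cartan embedding of $\phi$ in the adjoint representation, so this is the
usual notion, cf.\ \cite{BuGu}.

Let $\HH=L^2(S^1,\g)$, where $S^1$ has measure one, and let $\LL$ be the closed
subspace of those $x$ with $x(-\la)=\si x(\la)$. Thus the coefficients of the even
powers of $\la$ lie in $\kk$, and those of the odd powers lie in $\pp$. Let
$\LL_j\subset\LL$ consist of the elements which involve only powers $\la^i$ with
$i\ge -j$. Each $\Phi(z)$ is a unitary operator on $\LL$, which depends smoothly on
$z$ in the operator norm. Set
$$
W_j(z)=\Phi(z)\LL_j\qquad(j\in\Z),
$$
and let $P_j$ and $P_j^{\perp}$ be the orthogonal projections onto $W_j$ and its
complement. For any smooth $x:M\to\LL$, \eqref{frame} gives
\begin{equation}\label{deriv}
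(\Phi x)_z=\Phi\bigl(\nabla_zx+\la^{-1}[A,x]\bigr),\qquad
(\Phi x)_{\zbar}=\Phi\bigl(\nabla_{\zbar}x+\la[\bar A,x]\bigr).
\end{equation}
Hence $\pa_{\zbar}$ maps sections of $W_j$ to sections of $W_j$, and $\pa_z$ maps
them to sections of $W_{j+1}$.

\bigskip

B. \emph{Horizontal pairs}

\begin{defn}
A \emph{horizontal pair} over a Riemann surface consists of smooth closed
subbundles $S\subseteq S'$ of a trivial bundle of Hilbert spaces, such that
$\pa_{\zbar}$ preserves the sections of each, and $\pa_z$ maps sections of $S$ to
sections of $S'$. If $P,P'$ are the corresponding orthogonal projections, and
$\psi$ is a compactly supported Lipschitz section of the trivial bundle, we set
\begin{equation}\label{Q}
Q_{S,S'}(\psi)=\int |P^{\perp}\psi_{\zbar}|^2-|P'^{\perp}\psi_z|^2 .
\end{equation}
\end{defn}

The integral does not depend on the choice of complex coordinate.

\begin{lem}\label{lem:null}
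We have
\begin{equation}\label{Q2}
Q_{S,S'}(\psi)=\int |P'\psi_z|^2-|P\psi_{\zbar}|^2 ,
\end{equation}
and $Q_{S,S'}(\psi)$ depends only on the component $(P'-P)\psi$.
\end{lem}

\begin{proof}
Integration by parts gives $\int|\psi_z|^2=\int|\psi_{\zbar}|^2$, which turns
\eqref{Q} into \eqref{Q2}. The integrand of \eqref{Q} is unchanged when a section
of $S$ is added to $\psi$. Now let $\chi$ be a section of $S'^{\perp}$. For
sections $s$ of $S$ and $s'$ of $S'$,
$$
\langle\chi_z,s'\rangle=-\langle\chi,s'_{\zbar}\rangle=0
\quad\text{and}\quad
\langle\chi_{\zbar},s\rangle=-\langle\chi,s_z\rangle=0\,.
$$
So the integrand of \eqref{Q2} is unchanged when $\chi$ is added to $\psi$.
\end{proof}

By \eqref{deriv}, $(W_0,W_1)$ is a horizontal pair; write $Q=Q_{W_0,W_1}$.

\begin{prop}\label{prop:second}
Let $\psi:M\to\LL$ be Lipschitz with compact support, and let $Y:M\to\pp$ be the
coefficient of $\la^{-1}$ in $\Phi^{-1}\psi$. Then
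$$
I(Y)=Q(\psi)=\int_M|P_0^{\perp}\psi_{\zbar}|^2-|P_1^{\perp}\psi_z|^2 .
$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:null} we may take $\psi=\Phi(\la^{-1}Y)$. Then, by
\eqref{deriv}, the expressions \eqref{Q} and \eqref{Q2} for $Q(\psi)$ are
$$
\int|\nabla_{\zbar}Y|^2-\bigl|[A,Y]\bigr|^2
\quad\text{and}\quad
\int|\nabla_zY|^2-\bigl|[\bar A,Y]\bigr|^2 .
$$
Their mean is \eqref{I}.
\end{proof}

\medskip

C. \emph{Variations with poles}

\medskip

The form $Q$ does not see a simple pole whose residue lies in $W_0$.

\begin{lem}\label{lem:pole}
If $p\in M$ and $x\in W_0(p)$, then $P_0^{\perp}x/(z-p)$ extends to a locally
Lipschitz function on $M$.
\end{lem}

\begin{proof}
The function $u=P_0^{\perp}x$ is a smooth section of $W_0^{\perp}$ which vanishes
at $p$, so $u_{\zbar}(p)\in W_0(p)^{\perp}$. On the other hand,
$u_{\zbar}=-(P_0x)_{\zbar}$ lies in $W_0$. Hence $u_{\zbar}(p)=0$, and
$u=(z-p)u_z(p)+u_1$ with $u_1=O(|z-p|^2)$ and $\dd u_1=O(|z-p|)$. The quotient
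$u_1/(z-p)$ tends to zero at $p$, and has bounded derivative near $p$.
\end{proof}

Now let $M=\C$. Let $\TT$ be the vector space of finite sums
$$
\psi(z)=\sum_i\frac{x_i}{z-p_i}\qquad\bigl(p_i\in\C,\ x_i\in W_0(p_i)\bigr),
$$
and let $\TT_0$ be the subspace of those $\psi$ whose derivative $\psi_z$ is a
section of $W_1$ away from the poles.

\begin{prop}\label{prop:codim}
The codimension of\/ $\TT_0$ in $\TT$ is at most the index of $\phi$.
\end{prop}

\begin{proof}
Let $\TT'\subset\TT$ be a finite-dimensional subspace with $\TT'\cap\TT_0=0$.
Choose smooth functions $\zeta_r$ equal to $1$ for $|z|\le r$ and to $0$ for
$|z|\ge2r$, with $|\dd\zeta_r|\le2/r$. For $\psi\in\TT'$, the function
$\zeta_rP_0^{\perp}\psi$ is Lipschitz by Lemma \ref{lem:pole}. Away from the
poles it differs from $\zeta_r\psi$ by a section of $W_0$, so the two give the
same integrand in \eqref{Q}. Hence, for large $r$,
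$$
Q(\zeta_rP_0^{\perp}\psi)\le
\int_{r\le|z|\le2r}|\dd\zeta_r|^2|\psi|^2-\int_{|z|\le r}|P_1^{\perp}\psi_z|^2 .
$$
The first integral is $O(r^{-2})$, as $\psi=O(1/|z|)$. The second is a
non-negative Hermitian form on $\TT'$ which increases with $r$. The kernels of
these forms have intersection $\TT'\cap\TT_0=0$, so the form is positive definite
for large $r$. Thus $\psi\mapsto Q(\zeta_rP_0^{\perp}\psi)$ is negative definite on
$\TT'$ for large $r$. By Proposition \ref{prop:second}, the index of $\phi$ is at
least $\dim\TT'$.
\end{proof}

\section{Some Lie algebra}\label{sec:algebra}

Our variations will produce elements $Y\in\pp$ which satisfy
\begin{equation}\label{thin}
[Y,[Y,\kk]]=0\,.
\end{equation}
Such an element has $(\ad Y)^3=0$, and so is nilpotent. By
\cite[Proposition 4]{KoRa}, any non-zero nilpotent $Y\in\pp$ belongs to an
$\mathfrak{sl}_2$-triple $(h,Y,Y')$ with $h\in\kk$, $Y'\in\pp$ and $[h,Y]=2Y$. In
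particular,
\begin{equation}\label{JM}
Y\in[Y,\kk]\quad\text{whenever $Y$ satisfies \eqref{thin}.}
\end{equation}
The link with topology is the following, cf.\ \cite{BuRa}.

\begin{lem}\label{lem:pi2}
If some non-zero $Y\in\pp$ satisfies \eqref{thin}, then $\pi_2(N)\ne0$.
\end{lem}

\begin{proof}
Take a triple as above. By the representation theory of $\mathfrak{sl}_2$,
$(\ad Y)^2$ is injective on the eigenspaces of $\ad h$ with eigenvalue at most
$-2$. The eigenvalues of $\ad h$ on $\kk$ are integers, and are symmetric about
zero, so they lie in $\{-1,0,1\}$.

The triple integrates to a homomorphism $\mathrm{SL}(2,\C)\to G^{\C}$, so that
$t\mapsto\exp(2\pi\mathrm{i}th)$, $0\le t\le 1$, is a loop in a maximal torus of
$K^{\C}$. If this loop were contractible in $K^{\C}$, we could write
$h=\beta_1^{\vee}+\dots+\beta_n^{\vee}$ as a sum of coroots of $\kk$, with $n\ge1$
as small as possible. Then $\beta_1(\beta_i^{\vee})\ge0$ for all $i$, since
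otherwise $\beta_1^{\vee}+\beta_i^{\vee}$ would be a coroot or zero. This gives
$\beta_1(h)\ge2$, a contradiction. Hence $\pi_2(N)\cong\pi_1(K)\ne0$.
\end{proof}

\begin{lem}\label{lem:square}
Let $\s$ be a complex simple Lie algebra, with the Hermitian inner product given
by a compact form, and let $x,y\in\s$.

{\rm (i)} If\/ $\ad x\circ\ad y=0$, then $x=0$ or $y=0$.

{\rm (ii)} $\|(\ad x)^2\|\ge\frac18\|\ad x\|^2$.
\end{lem}

\begin{proof}
Let $(\ ,\ )$ be the invariant bilinear form for which the coroot of a long root
has square $2$. Put $x^*=-\bar x$, and scale the Hermitian norm so that
$|x|^2=(x,x^*)$. Let $(h,e,f)$ be the standard triple of a long root, with
$e=f^*$; then $(e,f)=1$. The eigenvalues of $\ad h$ lie between $-2$ and $2$, and
the two extreme eigenspaces are spanned by $f$ and $e$. On checking each
eigenspace we find that $[f,[f,y]]=-2(f,y)f$, and hence
\begin{equation}\label{quad}
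\bigl([x,[y,f]],f\bigr)=-\bigl([f,y],[f,x]\bigr)=-2(x,f)(y,f)\,.
\end{equation}
By invariance, \eqref{quad} holds with $f$ replaced by any point of its adjoint
orbit $\OO$. This orbit contains every long root vector.

(i) The orbit $\OO$ is a connected complex manifold which spans $\s$. So, if the
product of two linear forms vanishes on $\OO$, one of them is zero.

(ii) Let $\nu$ be the supremum of $|(x,f)|$ over the unit vectors $f\in\OO$. By
\eqref{quad}, $\|(\ad x)^2\|\ge2\nu^2$. Write $x=s_1+\mathrm{i}s_2$ with
$s_j^*=s_j$, and fix $j$. Choose a closed Weyl chamber containing $s_j$, and let
$(h,e,f)$ be the triple of the highest root. Then $\|\ad s_j\|=(s_j,h)$, and this
is at most $|(x,h)|$, since $(s_1,h)$ and $(s_2,h)$ are real. Now $h$ is the sum of
the two elements $\frac12\bigl(h\pm(e-f)\bigr)$. These are nilpotent unit vectors
of $\spn\{h,e,f\}$, and so lie in $\OO$. Thus $\|\ad s_j\|\le2\nu$, and
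$\|\ad x\|\le4\nu$.
\end{proof}

When $N$ is irreducible and Hermitian, $\g$ is simple and the centre of $\kk$ is
spanned by an element $J$. We have $\pp=\pp^+\oplus\pp^-$, where $\ad J=\pm\mathrm{i}$
on $\pp^{\pm}$, and $[\pp^+,\pp^+]=[\pp^-,\pp^-]=0$.

\begin{lem}\label{lem:herm}
Let $N$ be irreducible and Hermitian. Suppose that $Y\in\pp$ is non-zero and
satisfies \eqref{thin}, and that $Z\in\pp$ satisfies $[Z,[Y,\kk]]=0$. Then $Y$ and
$Z$ both lie in $\pp^+$, or both lie in $\pp^-$.
\end{lem}

\begin{proof}
First suppose that $u\in\pp^+$ and $w\in\pp^-$ satisfy $[w,[u,\kk]]=0$. Applying
this to $J$ gives $[u,w]=0$. So $\ad w\circ\ad u=\ad u\circ\ad w$, and this
operator vanishes on $\pp^+$ and $\pp^-$ as well as on $\kk$. By Lemma
\ref{lem:square}(i), $u=0$ or $w=0$.

Now write $Y=Y^++Y^-$. For $x\in\kk$, \eqref{thin} reads
$$
[Y^+,[Y^-,x]]+[Y^-,[Y^+,x]]=0\,.
$$
Taking $x=J$ gives $[Y^+,Y^-]=0$. The two terms are then equal for every $x$, and
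so both vanish. By the first paragraph one component of $Y$ is zero, say $Y^-$.
Finally, $[Z^-,[Y,\kk]]=[Z,[Y,\kk]]=0$, so that $Z^-=0$.
\end{proof}

\section{Classification of stable maps}\label{sec:stable}

A. \emph{Maps from the plane}

\medskip

\emph{Proof of Theorem \ref{thm:plane}.}
Since $\kk$ acts faithfully on $\pp$, and $(\ad A)^*=-\ad\bar A$, condition
\eqref{split} says that
\begin{equation}\label{V}
[A,V]=0\quad\text{and}\quad[A,\kk]\subseteq V.
\end{equation}
The formula $X=\Phi(\LL_0+\la^{-1}V)$ gives a one-to-one correspondence between
smooth subbundles $V$ of $\C\times\pp$ and smooth subbundles $X$ with
$W_0\subseteq X\subseteq W_1$. By \eqref{deriv}, the sections of $X$ are preserved
by $\pa_z$ and $\pa_{\zbar}$, that is, $X$ is constant, if and only if $V$ is
parallel and satisfies \eqref{V}.

Suppose that $\phi$ is stable. By Proposition \ref{prop:codim}, $x/(z-p)$ lies in
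$\TT_0$ whenever $x\in W_0(p)$. Hence
$$
W_0(p)\subseteq W_1(z)\qquad\text{for all }p,z\in\C\,,
$$
and the closed span $X$ of all the spaces $W_0(p)$ is a constant subbundle between
$W_0$ and $W_1$. Conversely, if there is such a constant $X$, then
$Q\ge Q_{X,X}$ by \eqref{Q}, and $Q_{X,X}=0$ by Lemma \ref{lem:null}. So $\phi$ is
stable, by Proposition \ref{prop:second}. This proves the first assertion.

Now let $V$ be parallel and satisfy \eqref{V}. Then $A$ satisfies \eqref{thin} at
every point, so (i) follows from Lemma \ref{lem:pi2}. In case (ii), Lemma
\ref{lem:herm} shows that at each point one of the components $A^{\pm}$ vanishes.
Each component satisfies $\nabla_{\zbar}A^{\pm}=0$, and so has isolated zeros or
vanishes identically. This gives (ii).

It remains to find $N'$. At each point set
$$
U=\{Y\in\pp:\ [Y,V]=0\ \text{and}\ [Y,\kk]\subseteq V\}\,.
$$
Parallel transport is by elements of $\Ad K$ and preserves $V$, so $U$ is a
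parallel subbundle; it contains $A$. Its elements satisfy \eqref{thin}. By
\eqref{JM}, $U\subseteq V$, so that $[U,U]=0$. By \eqref{JM} again, together with
the identity $B([x,Y],Y')=B(x,[Y,Y'])$, we have $B(U,U)=0$; thus $U$ and $\ov U$
are orthogonal.

We claim that $[U,[U,\pp]]\subseteq U$. Let $y,y'$ be the adjoint actions of two
elements of $U$, and $t$ that of an element of $\pp$. Then
$$
[y,[y',t]]=yy't-yty'-y'ty+ty'y\,.
$$
The first three terms map $\kk$ into $y\kk+y'\kk\subseteq V$, and the last
vanishes on $\kk$. The last three terms vanish on $V$, and so does the first, since
$tV\subseteq\kk$ and $yy'\kk=0$. This proves the claim.

It follows that $\h=[U,\ov U]$ preserves $U$ and $\ov U$, and that
$\g'=\h\oplus U\oplus\ov U$ is a bundle of subalgebras, invariant under $\si$ and
conjugation. These subalgebras are reductive, and we check that they have no
centre. A central element of $\g'$ lying in $\h$ is orthogonal to
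$[\g',\g']\supseteq\h$, and so is zero. If $Y+\ov{Y'}$ is central, with
$Y,Y'\in U$, then $[Y,\ov Y]=0$; so $\ad Y$ is normal as well as nilpotent, and
$Y=0$; similarly $Y'=0$.

The bundle $\g'$ is parallel for $\nabla$ and contains $A$ and $\bar A$, so
$\Ad F(z)\,\g'(z)=\g'(0)$ for all $z$. Let $G'\subseteq G$ be the compact
connected semisimple subgroup with complexified Lie algebra $\g'(0)$. Along any
path in $\C$, the velocity of $\phi$ is given by the Killing fields
$\Ad F(A\,\dd z+\bar A\,\dd\zbar)$, which come from $G'$. Hence $\phi$ stays in
the orbit $G'\phi(0)$. This orbit is totally geodesic, and is covered by
$N'=G'/H$, where $H$ is the identity component of $G'\cap K$. As $H$ preserves
$U(0)$, the space $N'$ is Hermitian symmetric, with $U(0)$ as its
$(1,0)$-tangent space at the base point. Lift $\phi$ to $N'$. The pull-back of
$T^{1,0}N'$ is parallel and agrees with $U$ at $0$, so it equals $U$. Since
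$A\in U$, the lift is holomorphic.
\qed

\bigskip

B. \emph{Maps from the disc}

\medskip

The next estimate holds for every $N$.

\begin{prop}\label{prop:local}
Let $\phi:\D\to N$ be a stable harmonic map, let $p\in\D$, and let
$0<\rho\le d<1-|p|$. Suppose that $\|\ad A\|\le1/(\sqrt2\,\rho)$ for
$|z-p|\le\rho$. Then
$$
\bigl\|(\ad A(p))^2|_{\kk}\bigr\|\le\frac{2\sqrt2}{\rho\,d}\,.
$$
\end{prop}

\begin{proof}
Translate the coordinate so that $p=0$, and normalize $\Phi$ at that point. Let
$x,y\in\kk$ be unit vectors. Set $f=1/z-\zbar/d^2$; this vanishes for $|z|=d$, and
$f_{\zbar}=-1/d^2$, $f_z=-1/z^2$. By Lemma \ref{lem:pole}, the function equal to
$fP_0^{\perp}x$ for $|z|\le d$, and to zero elsewhere, is Lipschitz. It gives the
same integrand in \eqref{Q} as $fx$ does for $0<|z|<d$. So stability and
Proposition \ref{prop:second} give
\begin{equation}\label{key}
\int_{|z|\le d}\frac{|P_1^{\perp}x|^2}{|z|^4}
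\le\frac1{d^4}\int_{|z|\le d}|P_0^{\perp}x|^2\le\frac{\pi}{d^2}\,.
\end{equation}

To bound the left-hand side from below we use a holomorphic section of $W_{-2}$.
Write $P=P_{-2}$ and $\Pi=P(0)$. For a unit vector $v\in\C$, the operator
$\Phi^{-1}(\pa_vP)\Phi=[\ad\alpha_{\la}(v),\Pi]$ is the sum of
$\Pi^{\perp}(\la^{-1}v\ad A)\Pi$ and its adjoint, and so has norm at most
$\|\ad A\|$. Hence $\|P(z)-\Pi\|\le1/\sqrt2$ for $|z|\le\rho$. For such $z$, $\Pi$
maps $W_{-2}(z)$ isomorphically onto $\LL_{-2}$, and the inverse has norm at most
$\sqrt2$. Let $s$ be the smooth section of $W_{-2}$ with $\Pi s=\la^2y$. Then
$|s|\le\sqrt2$. Further, $s_{\zbar}$ lies in $W_{-2}$ and $\Pi s_{\zbar}=0$, so $s$
is holomorphic.

Extend $B$ to $\LL$ by integration over $S^1$. Then $B(\LL_i,\LL_j)=0$ for
$i+j<0$, and so $B(W_1,W_{-2})=0$. The holomorphic function $\Theta=B(x,s)$
therefore satisfies $|\Theta|\le\sqrt2\,|P_1^{\perp}x|$. By \eqref{deriv},
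$s(0)$ and $s_z(0)$ lie in $\LL_{-1}$, and $s_{zz}(0)$ equals $(\ad A(0))^2y$
modulo $\LL_{-1}$. Thus
$$
\Theta(z)=\tfrac12\,B\bigl(x,(\ad A(0))^2y\bigr)\,z^2+O(z^3)\,.
$$
The mean value inequality for $|\Theta/z^2|^2$, with \eqref{key}, now gives
$$
\frac{\pi\rho^2}4\,\bigl|B\bigl(x,(\ad A(0))^2y\bigr)\bigr|^2
\le\int_{|z|\le\rho}\frac{|\Theta|^2}{|z|^4}\le\frac{2\pi}{d^2}\,.
$$
The result follows on taking the supremum over $x$ and $y$.
\end{proof}

\emph{Proof of Theorem \ref{thm:disc}.}
By Lemma \ref{lem:pi2} and the compactness of the unit sphere of $\pp$, there is
$c\in(0,1]$ such that
\begin{equation}\label{c}
\bigl\|(\ad Y)^2|_{\kk}\bigr\|\ge c\,\|\ad Y\|^2\qquad(Y\in\pp).
\end{equation}
Write $n(z)=\|\ad A(z)\|$. Fix $r<1$, let $p$ be a point at which
$(r-|z|)\,n(z)$ attains its maximum over $|z|\le r$, and set $d=r-|p|$. We claim
that $n(p)\,d\le8/c$. We may assume that $n(p)\,d\ge1/\sqrt2$. Then
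$\rho=1/\bigl(2\sqrt2\,n(p)\bigr)$ is at most $d/2$, so the choice of $p$ gives
$n\le2n(p)=1/(\sqrt2\,\rho)$ for $|z-p|\le\rho$. By \eqref{c} and Proposition
\ref{prop:local}, $c\,n(p)^2\le8\,n(p)/d$, as claimed.

Hence $r\,n(0)\le8/c$. Letting $r\to1$, and composing with the automorphisms of
$\D$, we obtain
\begin{equation}\label{grad}
\|\ad A(z)\|\le\frac{8}{c\,(1-|z|^2)}\,.
\end{equation}
As $\g$ is semisimple, this is the first assertion.

If $N$ is a group, take $G=N\times N$, with $K$ the diagonal, and $F=(\phi,1)$.
Then $A=\frac12(\theta,-\theta)$, where $\theta=\phi^{-1}\phi_z$. By Lemma
\ref{lem:square}(ii), applied to each simple ideal, \eqref{c} holds with $c=1/8$.
So \eqref{grad} gives $\|\ad\theta\|\le128/(1-|z|^2)$. Since
$\phi^{-1}\pa_v\phi=v\theta+\ov{v\theta}$, we obtain \eqref{universal}.
\qed

\section{Maps of finite index and rational subbundles}\label{sec:index}

A. \emph{A criterion for finite index}

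\medskip

Suppose that $\phi:\C\to N$ has finite uniton number, so that $\Phi$ involves only
powers $\la^i$ with $|i|\le m$, say. The same is true of $\Phi^{-1}$, which is the
transpose of $\Phi$ with respect to $B$. Hence
$$
\LL_{-m}\subseteq W_0\subseteq W_1\subseteq\LL_{m+1}\,.
$$
We identify the subspaces lying between $\LL_{-m}$ and $\LL_{m+1}$ with their
intersections with the finite-dimensional space $E=\LL_{m+1}\ominus\LL_{-m}$. Thus
$W_0$ and $W_1$ become holomorphic subbundles of $\C\times E$. Call a holomorphic
subbundle $X$ of $\C\times E$ \emph{rational} if it extends holomorphically to
$\CP^1$. Taking rational sections gives a one-to-one correspondence between such
subbundles and the $\C(z)$-subspaces of $E\otimes\C(z)$. We write $X_{(1)}$ for the
rational subbundle spanned by the rational sections of $X$ and their first
derivatives.

\begin{thm}\label{thm:criterion}
A harmonic map $\phi:\C\to N$ has finite index if and only if it has finite uniton
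number and there is a rational subbundle $X$ with
\begin{equation}\label{sandwich}
W_0\subseteq X\subseteq X_{(1)}\subseteq W_1\,.
\end{equation}
If the index is $k$, we can take $m=2k+2$.
\end{thm}

\begin{proof}
(i) Suppose that $\phi$ has finite index $k$. Let $x$ be a non-zero element of
$\kk$ or of $\la\pp$. The functions $q(\la^2)x/z$, where $q$ is a polynomial of
degree at most $k$, form a subspace of $\TT$ of dimension $k+1$. By Proposition
\ref{prop:codim}, there is a non-zero $q$ such that
$$
q(\la^2)\,\Phi_{\la}(z)^{-1}x\in\LL_1\qquad\text{for all }z\in\C\,.
$$
The left-hand side is holomorphic in $\la\in\C\setminus\{0\}$, so this says that it
has at most a simple pole at $\la=0$. Hence $\Phi_{\la}(z)^{-1}x$ has a pole of
order at most $2k+1$ there, and $\Phi_{\la}(z)^{-1}$ has one of order at most
$2k+2$. By \eqref{symm} the same holds at $\la=\infty$. Thus $\phi$ has finite
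uniton number, with $m=2k+2$.

Let $S\subseteq W_1$ be the rational subbundle spanned by all the rational
sections of $W_1$. Let $\beta:S\to E/S$ be the bundle map given by
$\beta(s)=s_z$ modulo $S$, and let $X\subseteq S$ be the rational subbundle which
agrees with $\ker\beta$ outside a finite set. Then
$X_{(1)}\subseteq S\subseteq W_1$, and it remains to show that $W_0\subseteq X$.

If this fails, it fails on an open set. We can then choose distinct points
$p_0,\dots,p_k$ and vectors $x_i\in W_0(p_i)\cap E$ with
$x_i\notin\ker\beta(p_i)$. By Proposition \ref{prop:codim}, some non-trivial
combination $\psi=\sum c_ix_i/(z-p_i)$ lies in $\TT_0$. Its derivative is a
rational section of $W_1$, and so of $S$. Choose $i$ with $c_i\ne0$. Near $p_i$,
$$
s=-(z-p_i)^2\psi_z=c_ix_i+O\bigl((z-p_i)^2\bigr)
$$
is a holomorphic section of $S$ with $s_z(p_i)=0$. Hence $x_i\in\ker\beta(p_i)$, a
contradiction.

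(ii) Conversely, suppose that $X$ is rational and satisfies \eqref{sandwich}. Then
$(X,X_{(1)})$ is a horizontal pair over $\CP^1$. Given $Y:\C\to\pp$ smooth with
compact support, the function $\psi=\Phi(\la^{-1}Y)$ has values in $E$. Let
$\psi_X$ be its component in $X_{(1)}\ominus X$. By Proposition
\ref{prop:second}, \eqref{sandwich} and Lemma \ref{lem:null},
$$
I(Y)=Q(\psi)\ge Q_{X,X_{(1)}}(\psi)=Q_{X,X_{(1)}}(\psi_X)\,.
$$
So the index of $\phi$ is at most that of $Q_{X,X_{(1)}}$ on sections of
$X_{(1)}\ominus X\cong X_{(1)}/X$. On such sections, the first term of \eqref{Q} is
the squared norm of the $\ov\pa$-operator of $X_{(1)}/X$, and the second has order
zero. The form therefore comes from a self-adjoint elliptic operator on $\CP^1$
which is bounded below, and it has finite index.
\end{proof}

\medskip

B. \emph{Maps of infinite energy}

\medskip

We shall use the normalized meromorphic frame of \cite{DPW}, which is easy to
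construct when $\phi$ has finite uniton number. Let $\HH_+\subset\HH$ be the
subspace of elements with no negative powers of $\la$, and set $W=\Phi\HH_+$. Then
$\la^m\HH_+\subseteq W\subseteq\la^{-m}\HH_+$, and $W/\la^m\HH_+$ is a holomorphic
subbundle of a trivial bundle of finite rank. By \eqref{deriv}, its second
fundamental form has the same Hilbert--Schmidt norm as $\ad A$. Hence
\begin{equation}\label{energy}
\text{$\phi$ has finite energy if and only if $W$ is rational.}
\end{equation}
Indeed, a holomorphic map from $\C$ to a Grassmannian has finite energy if and only
if it extends to $\CP^1$.

Deleting the negative powers of $\la$ gives a holomorphic bundle map
$W/\la^m\HH_+\to\HH_+/\la^m\HH_+$. It is the identity at $z=0$, and so has a
meromorphic inverse. Thus, for $z$ outside a discrete set and $x\in\g$, there is a
unique element of $W(z)$ of the form
$$
gx=x+\la^{-1}g_1(z)x+\dots+\la^{-m}g_m(z)x\,,
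$$
and the endomorphisms $g_j$ are meromorphic on $\C$. The bracket $[gx,gy]$ lies in
$W$, so uniqueness gives $[gx,gy]=g[x,y]$. Uniqueness and \eqref{symm} also give
$g_{-\la}=\si g_{\la}\si$. The function $B(gx,gy)$ is a polynomial both in $\la$
and in $\la^{-1}$, and so equals $B(x,y)$. It follows that $g$ is an automorphism of
$\g$ whose inverse is a polynomial in $\la^{-1}$, and that $b=\Phi^{-1}g$ and
$b^{-1}$ are polynomials in $\la$. Now $g^{-1}g_z$ has only negative powers of
$\la$, and equals $b^{-1}\ad(a+\la^{-1}A)\,b+b^{-1}b_z$. Hence
\begin{equation}\label{g}
W_j=g\LL_j\,,\qquad g^{-1}g_z=\la^{-1}\ad\xi\,,\qquad A=b_0\,\xi\,,
\end{equation}
where $\xi$ is a meromorphic function with values in $\pp$, and $b_0$, the value of
$b$ at $\la=0$, is an automorphism of $\g$ which commutes with $\si$.

\begin{prop}\label{prop:trans}
Suppose that $\phi:\C\to N$ is harmonic, with finite index and infinite energy.
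Then there is a meromorphic function $Y:\C\to\pp$, not identically zero, with
$$
[Y,[Y,\kk]]=0\quad\text{and}\quad[\xi,[Y,\kk]]=0\,.
$$
\end{prop}

\begin{proof}
By Theorem \ref{thm:criterion}, $\phi$ has finite uniton number and there is a
rational $X$ satisfying \eqref{sandwich}. By \eqref{energy}, some matrix entry of
some $g_j$ is not rational. A meromorphic function on $\C$ which is algebraic over
$\C(z)$ has polynomial growth near infinity, and so is rational; hence this entry is
transcendental over $\C(z)$. The field $\M$ of meromorphic functions on $\C$ has
characteristic zero, so it has a derivation $\delta$ which vanishes on $\C(z)$ but
not on this entry.

Let $\delta$ act on Laurent polynomials in $\la$ with meromorphic coefficients,
coefficient by coefficient. Then $g^{-1}\delta g$ is a non-zero derivation of the
Lie algebra $\g\otimes\M[\la^{-1}]$, linear over $\M[\la^{-1}]$, with no constant
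term. Since $\g$ is semisimple,
$$
g^{-1}\delta g=\ad\eta\,,\qquad
\eta=\la^{-1}\eta_1+\dots+\la^{-\ell}\eta_{\ell}\,,\qquad\eta_{\ell}\ne0\,,
$$
where $\eta_j\in\g\otimes\M$. The symmetry of $g$ gives $\eta_1\in\pp\otimes\M$.

The meromorphic sections of $X$ are combinations, with coefficients in $\M$, of
rational sections, and so they are preserved by $\delta$. Let $x$ be a constant
element of $\kk$ or of $\la\pp$. Then $gx$ is a meromorphic section of
$W_0\subseteq X$. By \eqref{sandwich}, the functions $\delta(gx)$, $\delta^2(gx)$
and $\pa_z\delta(gx)$ are sections of $W_1=g\LL_1$. Applying $g^{-1}$, we see that
$$
[\eta,x]\,,\qquad[\eta,[\eta,x]]+\delta[\eta,x]\,,\qquad
\la^{-1}[\xi,[\eta,x]]+\pa_z[\eta,x]
$$
all have values in $\LL_1$. As the first does, so do $\delta[\eta,x]$ and
$\pa_z[\eta,x]$. Hence
\begin{equation}\label{eta}
[\eta,[\eta,x]]\in\LL_1\quad\text{and}\quad\la^{-1}[\xi,[\eta,x]]\in\LL_1\,.
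\end{equation}
If $\ell\ge2$, the lowest power of $\la$ in the first relation shows that
$(\ad\eta_{\ell})^2$ vanishes on both $\kk$ and $\pp$. Then $\eta_{\ell}=0$, by
Lemma \ref{lem:square}(i) applied to each simple ideal, which is a contradiction.
So $\ell=1$, and \eqref{eta} with $x\in\kk$ gives the result with $Y=\eta_1$.
\end{proof}

\emph{Proof of Theorem \ref{thm:index}.}
The first assertion is part of Theorem \ref{thm:criterion}. A harmonic map of finite
energy extends smoothly to the $2$-sphere \cite{SaUh}, and so has finite index. A
holomorphic or antiholomorphic map into a Hermitian symmetric space satisfies
\eqref{V} with $V=\pp^+$ or $\pp^-$, and so is stable.

Conversely, let $\phi$ have finite index and infinite energy, and let $Y$ be given
by Proposition \ref{prop:trans}. By Lemma \ref{lem:pi2}, $\pi_2(N)\ne0$; this proves
(i). In case (ii), Lemma \ref{lem:herm} shows that $\xi(z)\in\pp^+\cup\pp^-$
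outside a discrete set. The automorphism $b_0$ preserves the centre of $\kk$, so it
maps $J$ to $\pm J$ and preserves $\pp^+\cup\pp^-$. By \eqref{g} and continuity, one
of $A^{\pm}$ vanishes at each point. As in the proof of Theorem \ref{thm:plane}, one
of them vanishes identically.
\qed

\medskip

Our last example shows that Theorem \ref{thm:criterion} admits further maps when
$\pi_2(N)=\Z_2$.

\begin{exm}\label{exm:wu}
Let $N=\mathrm{SU}(3)/\mathrm{SO}(3)$, so that $\kk$ and $\pp$ consist of the
skew-symmetric and the trace-free symmetric complex matrices. Choose $y,v\in\C^3$
with $y\ne0$, $y^Ty=y^Tv=0$ and $v^Tv=1$, and set $e=yv^T+vy^T$. Then $e^2=yy^T$,
and $V=\spn\{e,e^2\}$ is an abelian subspace of $\pp$ which contains $[e^2,\kk]$.
Let $\mu$ be any transcendental entire function with $\mu(0)=0$, and set
$$
g=\exp\bigl(\la^{-1}\ad(ze+\mu e^2)\bigr),\qquad\xi=e+\mu'e^2 .
$$
Then $g^{-1}g_z=\la^{-1}\ad\xi$. By \cite{DPW}, the unitary factor in the Iwasawa
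decomposition of $g$ is the extended frame of a harmonic map $\phi:\C\to N$. This
map has finite uniton number, and $g$ is its normalized frame.

The operator $\la^{-1}\ad e^2$ preserves $\LL_0+\la^{-1}V$, so
$$
X=g(\LL_0+\la^{-1}V)=\exp(\la^{-1}z\ad e)(\LL_0+\la^{-1}V)
$$
is rational. It satisfies \eqref{sandwich} because $[\xi,V]=0$. Hence $\phi$ has
\emph{finite index}. It has \emph{infinite energy} by \eqref{energy}, since $g$ is
not rational. Finally, $A(0)=\xi(0)$ is a regular nilpotent matrix, so
$(\ad A(0))^3\ne0$. Thus \eqref{V} cannot hold, and $\phi$ is \emph{unstable}.
\end{exm}

\end{document}
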